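# Low Mach number limit of dissipative particle dynamics: convergence to Leray solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ideal fluid of dissipative particle dynamics, in which particles move in the continuum and exchange momentum through pairwise friction and noise. The scaling is diffusive, the Mach number is $\varepsilon$, and the number of particles is at least a fixed power of $1/\varepsilon$. We prove that the empirical momentum approaches, in probability, the set of Leray solutions of the incompressible Navier–Stokes equations. The result holds in every dimension $d\ge2$, on every time interval, and for arbitrary, possibly ill-prepared, initial data of finite energy. The viscosity is the sum of the kinetic and dissipative contributions predicted by Marsh, Backx and Ernst. The proof transfers the entropy estimate of kinetic theory to individual trajectories of the particle system, and does not use propagation of chaos.

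**Key words.** Dissipative particle dynamics, low Mach number flows, hydrodynamic limit, Leray solutions, relative entropy.

**AMS subject classifications.** 60K35, 35Q30, 82C40, 76M28

## 1. Introduction

Consider $N$ particles with positions $x_i$ in the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\geq2$, and velocities $v_i\in\mathbb R^d$. For $t\in(0,T)$, they obey the equations of dissipative particle dynamics (DPD) without conservative force:
$$
dx_i=\frac{v_i}{\varepsilon}\,dt,\qquad
dv_i=-\frac1{\varepsilon^2N}\sum_{j\ne i}\sigma_{ij}(\sigma_{ij}\cdot v_{ij})\,dt+\Big(\frac2{\varepsilon^2N}\Big)^{1/2}\sum_{j\ne i}\sigma_{ij}\,dB_{ij}.\tag{1.1}
$$
Here $v_{ij}=v_i-v_j$, the $B_{ij}=B_{ji}$, $i<j$, are independent real Brownian motions, and
$$
\sigma_{ij}=\sigma_\varepsilon(x_i-x_j),\qquad \sigma_\varepsilon(x)=\varepsilon^{-d/2}\sigma(x/\varepsilon),\qquad \sigma(a)=\varpi(|a|)\frac a{|a|},\qquad\sigma(0)=0 .
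$$
The weight $\varpi\ge0$ is Lipschitz, vanishes on $[1,\infty)$, and satisfies $\varpi(0)>0$. We set $\omega=|\sigma|^2$ and $\omega_\varepsilon=|\sigma_\varepsilon|^2$. The usual choice $\omega(a)=\gamma(1-|a|)_+^2$ is allowed.

In microscopic units, (1.1) describes a fluid with unit interaction range and unit temperature, in a box of side $1/\varepsilon$, during a time $T/\varepsilon^2$. Its density is $N\varepsilon^d$, and the friction of each pair is divided by this density. We consider flows of Mach number $\varepsilon$, so the quantity of interest is
$$
u_\varepsilon(t)=\frac1{\varepsilon N}\sum_{i=1}^Nv_i(t)\,\delta_{x_i(t)} .
$$
Assuming molecular chaos, Marsh, Backx and Ernst [19] replace (1.1) by the kinetic equation
$$
\varepsilon^2\partial_tf+\varepsilon\,\xi\cdot\nabla_xf=\operatorname{div}_\xi\int(\sigma_\varepsilon\otimes\sigma_\varepsilon)(x-y)\big(f_*\nabla_\xi f-f\nabla_{\xi_*}f_*+(\xi-\xi_*)ff_*\big)\,dy\,d\xi_*,\tag{1.2}
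$$
where $f=f(t,x,\xi)$ and $f_*=f(t,y,\xi_*)$. Their Chapman–Enskog expansion formally leads to
$$
\operatorname{div}u=0,\qquad\partial_tu+\operatorname{div}(u\otimes u)-\nu\Delta u+\nabla\pi=0,\tag{1.3}
$$
with
$$
\nu=\nu_K+\nu_D,\qquad\nu_K=\frac1{2\lambda},\qquad\lambda=\frac1d\int\omega,\qquad\nu_D=\frac1{2d(d+2)}\int|a|^2\omega(a)\,da.\tag{1.4}
$$
For the usual weight and $d=3$, this gives $\nu=45/(4\pi\gamma)+2\pi\gamma/1575$.

DPD was introduced in [16, 9] and has become a standard method for mesoscopic flows [14, 10]. Its use rests on the expectation that (1.3) holds at large scales. At moderate densities, simulations depart from (1.4). Masters and Warren [20] explain this by pair collisions, and argue that the theory of [19] should be recovered for weak scattering and at high density. Rigorous work on the model has addressed other questions, such as ergodicity in one dimension [26], and we know of no proof of its Navier–Stokes limit.

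Such proofs exist for stochastic lattice gases. Esposito, Marra and Yau [8] obtained smooth solutions, and Quastel and Yau [23] obtained weak solutions in dimension three. In both works the viscosity is given by a variational formula. Weakly asymmetric models yield explicit viscosities [2], and recently led to classical solutions in every dimension $d\ge2$ [21].

In the continuum, the results known to us concern smooth flows. They include Hamiltonian systems with weak noise [22], systems with long-range pressure and friction forces [4], and hard spheres with a Knudsen number that decreases very slowly with $N$ [5]. At the kinetic level, the passage from the Boltzmann equation to Leray solutions was initiated by Bardos, Golse and Levermore [1] and completed by Golse and Saint-Raymond [12, 13]. For a local nonlinear Fokker–Planck operator, see [3].

We prove here (Theorem 4.5) that there is $n_0=n_0(d)$ such that, if $N\ge\varepsilon^{-n_0}$, the solenoidal part of $u_\varepsilon$ approaches the set of Leray solutions of (1.3)–(1.4), in probability and uniformly in time. The limit flow need not be small, smooth or unique. We thus obtain a counterpart of the law of large numbers of [23] for an off-lattice system, with an explicit viscosity.

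Two difficulties arise. First, the entropy bound excludes neither vacuum, where the friction degenerates, nor dense and fast clusters. We deal with them by renormalization and velocity averaging, following the strategy of [12, 13]. Since the collision operator is diffusive, renormalization creates an additional conservation defect, which is treated in Lemma 2.6.

Second, comparing (1.1) with a solution of (1.2) by Gronwall's lemma would require exponentially many particles. We show instead that the smoothed empirical measure is itself an approximate renormalized solution of (1.2). Its entropy inequality comes from a Feynman–Kac estimate, a classical tool for hydrodynamic limits [17]. We use it in $L^p$, with $p$ close to $1$, to keep the exact constant in front of the dissipation.

Section 2 is deterministic and treats the limit of approximate solutions of (1.2). Section 3 introduces the smoothed unknowns attached to the particles. Section 4 shows that they satisfy the assumptions of Section 2, and ends with the main theorem. The construction of the dynamics and the Feynman–Kac estimate are given in Appendix A.

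## 2. Incompressible limit in the kinetic setting

### 2.1. Approximate solutions

We fix $T>0$ and $s>d/2+1$. We denote by $\mathbb P$ the Leray projector and by $\mathbb Du$ the symmetric part of $\nabla u$.

**Definition 2.1 (Leray solutions).** Let $u_0\in L^2(\mathbb T^d)^d$ and $E_0\ge\frac12\|u_0\|_{L^2}^2$. The set $\mathcal L(u_0,E_0)$ consists of the distributional solutions $u\in L^2(0,T;H^1)$ of (1.3) which are weakly continuous from $[0,T]$ to $L^2$, and satisfy $u(0)=\mathbb Pu_0$ and
$$
\frac12\|u(t)\|_{L^2}^2+\nu\int_0^t\|\nabla u\|_{L^2}^2\le E_0\qquad\text{for all }t\in[0,T].\tag{2.1}
$$

Let $M(\xi)$ be the standard Gaussian density and $M_U=M(\cdot-U)$. We write $z=(x,\xi)$ and $z_*=(y,\xi_*)$, and a star indicates evaluation at $z_*$. Without an argument, $\sigma$ stands for $\sigma_\varepsilon(x-y)$. The bracket $\langle F\rangle$ is the Lebesgue integral of $F$ over $t\in(0,T)$ and over all the other variables on which $F$ depends. Constants implicit in $\lesssim$ do not depend on $\varepsilon$ or $N$.

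To a positive probability density $f(z)$, we associate
$$
G=\frac fM,\qquad\rho=\int f\,d\xi,\qquad\zeta=\nabla_\xi\log G,\qquad\rho U=\int\xi f\,d\xi=\int\zeta f\,d\xi,
$$
$$
q=\sigma\cdot(\zeta-\zeta_*),\qquad\bar q=\sigma\cdot(\zeta-U_*),
$$
and the sets $S=\{z:\ G\le4\text{ or }\rho\le2\}$ and $\Omega=\{(z,z_*):\ z\in S\text{ or }z_*\in S\}$. The entropy and the restricted dissipation are
$$
H=\int f\log G\,dz,\qquad D=\frac12\iint_\Omega q^2ff_*\,dz\,dz_* .
$$

We fix two smooth functions on $[0,\infty)$:

- $\Gamma_0$ takes values in $[0,1]$, is supported in $[\frac12,\frac32]$, and equals $1$ at the point $1$ only.
- $\Gamma_1$ satisfies $0\le\Gamma_1(G)\le G$, with $\Gamma_1(G)=G$ on $[0,2]$, and is constant on $[3,\infty)$.

For $\Gamma\in\{\Gamma_0,\Gamma_1\}$, we set $h_\Gamma=\Gamma(G)-1$ and
$$
\mathcal C_\Gamma(\psi)=\iint q\;\sigma\cdot\nabla_\xi\big(\Gamma'(G)\psi\big)\,ff_*\,dz\,dz_*=\iint\bar q\;\sigma\cdot\big(\Gamma'(G)\nabla_\xi\psi+\psi\,G\Gamma''(G)\,\zeta\big)f\rho_*\,dz\,dy.\tag{2.2}
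$$
Let $K=(160\log(1/\varepsilon))^{1/2}$ and $\chi_K=\chi_1(\cdot/K)$. Here $0\le\chi_1\le1$ is smooth, radial, supported in the unit ball, and equal to $1$ for $|\xi|\le\frac12$. The renormalized density and momentum fluctuations are
$$
r=\frac1\varepsilon\int h_{\Gamma_1}\chi_KM\,d\xi,\qquad j=\frac1\varepsilon\int h_{\Gamma_1}\,\xi\,\chi_KM\,d\xi .
$$

**Definition 2.2 (Approximate kinetic solutions).** Let $\varepsilon\to0$ along a sequence. For each $\varepsilon$, let $f=f_\varepsilon(t,z)$ be a positive probability density in $z$. We assume that $f$ and its $z$-derivatives are continuous in $(t,z)$ and have Gaussian decay in $\xi$, and that $\zeta$ grows at most linearly. This sequence is an approximate kinetic solution with energy $E_0$ if there are $\tau=\tau_\varepsilon\le\varepsilon^{10}$ and a fixed $b>0$ such that the following hold.

(H1) Uniformly in $t\in[0,T]$, $\ H(t)+\varepsilon^{-2}\int_0^tD\le\varepsilon^2(E_0+o(1))$.

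(H2) For $\Gamma\in\{\Gamma_0,\Gamma_1\}$, all $t\in[0,T]$ and all Lipschitz $\psi(t,x,\xi)$ supported in $|\xi|\le K$,
$$
\Big|\Big[\int h_\Gamma\psi M\,dz\Big]_0^t-\int_0^t\Big(\int h_\Gamma\big(\partial_t\psi+\tfrac1\varepsilon\xi\cdot\nabla_x\psi\big)M\,dz-\frac1{\varepsilon^2}\mathcal C_\Gamma(\psi)\Big)\Big|\le\tau\|\psi\|_{W^{1,\infty}} .
$$

(H3) $|\nabla_xf|\le\tau^{-b}$.

In the rest of this section, $f$ is such a sequence.

### 2.2. A priori estimates

Let $\Pi(c)=c\log c-c+1$. We shall use the elementary inequalities
$$
(\sqrt c-1)^2\le\Pi(c),\qquad cc'\le\Pi(c)+e^{c'},\qquad\int_{|\xi|\ge K/2}e^{|\xi|^2/8}M_U\,d\xi\lesssim\varepsilon^{10}\quad(|U|\le1).\tag{2.3}
$$

**Lemma 2.3 (Consequences of the entropy inequality).** *Under (H1) alone, one has, uniformly in time,*
$$
\int\big((\sqrt G-1)^2+h_\Gamma^2\big)M\,dz+\int\big((\sqrt\rho-1)^2+(\rho-2)_++\rho|U|^2\big)dx\lesssim\varepsilon^2,\tag{2.4}
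$$
$$
\|\varepsilon^{-1}\rho U-j\|_{L^1(\mathbb T^d)}\lesssim K\varepsilon .\tag{2.5}
$$
*Moreover,*
$$
\langle\mathbf 1_S\,\bar q^2f\rho_*\rangle\lesssim\varepsilon^4,\qquad\langle\mathbf 1_{G\le4}\,(\sigma\cdot\zeta)^2f\rho_*\rangle\lesssim\varepsilon^2,\tag{2.6}
$$
$$
|\langle\mathcal C_\Gamma(\psi)\rangle|\lesssim\varepsilon^2\langle|\nabla_\xi\psi|^2M\rangle^{1/2}+\varepsilon^3\big(\|\psi\|_\infty+\|\nabla_\xi\psi\|_\infty\big).\tag{2.7}
$$

*Proof.* We have
$$
H=\int\Pi(G)M\,dz=\int\Big(\Pi(\rho)+\frac12\rho|U|^2+\mathcal H\Big)dx,\qquad\mathcal H=\int\Pi\Big(\frac f{\rho M_U}\Big)\rho M_U\,d\xi\ge0,
$$
which gives (2.4). Next, $|\rho U-\varepsilon j|$ is bounded by the integral of $|\xi|f$ over $\{G\ge2\}\cup\{|\xi|\ge K/2\}$. On $\{G\ge2,\ |\xi|\le K/2\}$, we use $G\lesssim\Pi(G)$. On $\{|\xi|\ge K/2\}$, we use (2.3) with $c=G$ and $c'=|\xi|^2/8$. This yields (2.5).

Jensen's inequality gives $\rho_*\bar q^2\le\int q^2f_*\,d\xi_*$, hence the first bound in (2.6). The second one follows from $\sigma\cdot\zeta=\bar q+\sigma\cdot U_*$, from $\int\mathbf 1_{G\le4}f\,d\xi\le4$, and from (2.4).

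Finally, writing $\rho_*\le2+(\rho_*-2)_+$, we find
$$
\langle\mathbf 1_{G\le4}|\sigma|^2|\nabla_\xi\psi|^2f\rho_*\rangle\lesssim\langle|\nabla_\xi\psi|^2M\rangle+\varepsilon^2\|\nabla_\xi\psi\|_\infty^2 .
$$
Estimate (2.7) then results from (2.2), (2.6) and the Cauchy–Schwarz inequality. ∎

The next result is an averaging lemma of the type introduced in [11, 7], adapted to the error terms of (H2). For $k$ a power of $2$, let $\Delta_k$ be the Littlewood–Paley block of spatial frequency $k$, and $\Delta_{\le k}$ the associated low-pass filter. We call a sequence of functions of $(t,x)$ *square equi-integrable* if it is bounded in $L^\infty$ up to a remainder which is arbitrarily small in $L^2$ as $\varepsilon\to0$.

**Lemma 2.4 (Control of the velocity averages).** *Let $\chi_\varepsilon\to\chi$ in $L^2(M\,d\xi)$ and $m=\int h_\Gamma\chi_\varepsilon M\,d\xi$. Then*
$$
\lim_{k\to\infty}\limsup_{\varepsilon\to0}\ \varepsilon^{-1}\|m-\Delta_{\le k}m\|_{L^2((0,T)\times\mathbb T^d)}=0,
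$$
*and $m/\varepsilon$ is square equi-integrable.*

*Proof.* By (2.4), $m/\varepsilon$ is bounded in $L^\infty(0,T;L^2)$, so the second assertion follows from the first. By (2.4) and density, we may assume that $\chi_\varepsilon=\chi\in C_c^\infty$.

Let $1\le L\le k^{1/3}$ and $\mu=k/L$. Let $n=\Delta_k^2m$, extended by zero outside $[0,T]$, and set
$$
\psi(t,x,\xi)=\chi(\xi)\int_0^\infty e^{-\mu t'}n(t+\varepsilon t',x+t'\xi)\,dt' .
$$
Then $(\mu-\varepsilon\partial_t-\xi\cdot\nabla_x)\psi=\chi n$ and $\psi(T)=0$. Since $h_\Gamma$ is bounded, $|n|\lesssim1$ and $|\nabla n|\lesssim k$. Hence, on $[0,T]$,
$$
\|\psi\|_\infty+\|\nabla_\xi\psi\|_\infty\lesssim\frac{L^2}k,\qquad\|\psi\|_{W^{1,\infty}}\lesssim\frac L\varepsilon,\qquad\langle|\nabla_\xi\psi|^2M\rangle^{1/2}\lesssim\frac{L^2}k\|n\|_{L^2}.
$$
For $c\in\mathbb R$ and $|l|\simeq k$, one has $\int\chi^2M\,(\mu^2+(c+l\cdot\xi)^2)^{-1}d\xi\lesssim(\mu k)^{-1}$. Plancherel's theorem in $(t,x)$ thus gives
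$$
\mu\langle\psi^2M\rangle^{1/2}\lesssim L^{-1/2}\|n\|_{L^2}.
$$
We now write
$$
\|\Delta_km\|_{L^2}^2=\mu\langle h_\Gamma\psi M\rangle-\langle h_\Gamma(\varepsilon\partial_t\psi+\xi\cdot\nabla_x\psi)M\rangle .
$$
By (H2), the last term, with its sign, equals $\varepsilon\int h_\Gamma\psi M\,dz\,|_{t=0}-\varepsilon^{-1}\langle\mathcal C_\Gamma(\psi)\rangle+O(\tau L)$. Using (2.4), (2.7) and $L^2/k\le1/L$, we obtain
$$
\|\Delta_km\|_{L^2}^2\lesssim\varepsilon L^{-1/2}\|\Delta_km\|_{L^2}+\varepsilon^2L^{-1}+\tau L .
$$
The choice $L=\min(k^{1/3},\tau^{-1/2})$ yields $\|\Delta_km\|_{L^2}^2\lesssim\varepsilon^2k^{-1/3}+\tau^{1/2}$. For $k\ge\tau^{-b-1}$, we use instead $\|\Delta_km\|_{L^2}\lesssim\tau^{-b}/k$, which comes from (H3). Summing over the blocks,
$$
\|m-\Delta_{\le k}m\|_{L^2}^2\lesssim\varepsilon^2k^{-1/3}+\tau^{1/2}\log(1/\tau),
$$
and the last term is $o(\varepsilon^2)$. ∎

The entropy bound allows $f$ to be far from equilibrium on a set of measure $O(\varepsilon^2)$. We now improve this to $o(\varepsilon^2)$. Let
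$$
I=\int|\zeta-U|^2f\,d\xi,\qquad R=\int_{\{G\ge2\}\cup\{|\xi|\ge K/2\}}(1+|\xi|^2)f\,d\xi .
$$
With this notation, the Gaussian logarithmic Sobolev inequality [15] reads $\mathcal H\le I/2$.

**Lemma 2.5 (Control of the exceptional set).** *There is a set $\mathcal B\subset(0,T)\times\mathbb T^d$ such that, with $\mathcal X$ the characteristic function of its complement:*

(i) $|\mathcal B|+\langle(1-\mathcal X)(1+|\xi|)f\rangle=o(\varepsilon^2)$;

(ii) *outside $\mathcal B$, one has $|\rho-1|+|U|\le\frac14$ and $\int(1+|\xi|^2)f\,d\xi\lesssim1$;*

(iii) $\langle\mathcal XI\rangle\lesssim\varepsilon^4$ *and* $\langle\mathcal XR\rangle=o(\varepsilon^2)$;

(iv) *$w=\mathcal XU/\varepsilon$ is square equi-integrable, and $w-j\to0$ in $L^2((0,T)\times\mathbb T^d)$.*

*Proof.* Let $m_0=\int(1-\Gamma_0(G))\chi_1M\,d\xi\ge0$ and $c_0=\int\chi_1M\,d\xi$. For a small constant $\theta\le c_0\lambda/2$, define
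$$
\mathcal B_1=\{m_0\ge\theta\}\cup\{\omega_\varepsilon*m_0\ge\theta\},\qquad\mathcal B=\mathcal B_1\cup\{I\ge\varepsilon\}.
$$
By Lemma 2.4, $m_0/\varepsilon$ is square equi-integrable, hence so is $\omega_\varepsilon*m_0/\varepsilon$. Chebyshev's inequality then gives $|\mathcal B_1|=o(\varepsilon^2)$.

The truncated density $\rho^\flat=\int\mathbf 1_{G\le4}f\,d\xi$ satisfies $\rho^\flat\ge(c_0-m_0)/2$. Since $\int\sigma\otimes\sigma\,dy=\lambda\,\mathrm{Id}$, the matrix $A^\flat=\int\sigma\otimes\sigma\,\rho^\flat_*\,dy$ is at least $\frac14c_0\lambda\,\mathrm{Id}$ outside $\mathcal B_1$. As $U$ is the mean value of $\zeta$,
$$
2D\ge\iint\mathbf 1_{G_*\le4}\,q^2ff_*\ge\int(\zeta-U)\cdot A^\flat(\zeta-U)\,f\,dz .
$$
The integral of $I$ outside $\mathcal B_1$ is therefore $O(\varepsilon^4)$, and $|\mathcal B|=o(\varepsilon^2)$. By (2.3) with $c'=\mu(1+|\xi|)$,
$$
\mu\langle(1-\mathcal X)(1+|\xi|)f\rangle\lesssim\varepsilon^2+C_\mu|\mathcal B| .
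$$
Since $\mu$ is arbitrary, (i) follows.

Outside $\mathcal B$, we have $\int(\sqrt f-\sqrt{\rho M_U})^2d\xi\le\mathcal H\le\varepsilon$ and $m_0<\theta$. Thus, on the ball $|\xi|\le\frac12$, the affine function $\log(\rho M_U/M)=\log\rho+U\cdot\xi-|U|^2/2$ tends to $0$ in measure as $\theta,\varepsilon\to0$, uniformly in $(t,x)$. Its coefficients then tend to $0$. Given $\theta_1\le\frac14$, we can therefore fix $\theta$ so that $|\rho-1|+|U|\le\theta_1$ outside $\mathcal B$ for small $\varepsilon$.

We claim that, outside $\mathcal B$ and with a constant independent of $\theta_1$,
$$
R\lesssim K^2I+|U|^4+\varepsilon^{10}.\tag{2.8}
$$
To see this, we split the domain of integration into three parts.

- The set $|\xi|\ge K/2$ contributes $O(\mathcal H+\varepsilon^{10})$, by (2.3) with $c=f/(\rho M_U)$.
- The set where $|\xi|\le K/2$ and $f\ge\frac43\rho M_U$ contributes $O(K^2\mathcal H)$.
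- On the rest of $\{G\ge2\}$, we have $f\le2M_U$ and $\rho M_U\ge\frac32M$, so that $|\xi||U|\ge\log\frac65$. This part contributes $O(|U|^4)$.

This proves (2.8). In particular $R\lesssim1$ outside $\mathcal B$, which completes (ii).

We have $|\rho U-\varepsilon j|\le R$. For $\theta_1$ small, the term $|U|^4$ in (2.8) can be absorbed, and
$$
|w|\lesssim|j|+\varepsilon^{-1}K^2\mathcal XI+\varepsilon^9 .
$$
The last two terms tend to $0$ in $L^2$, since $\langle\mathcal XI^2\rangle\lesssim\varepsilon^5$. By Lemma 2.4, $w$ is square equi-integrable. As $\mathcal XU$ is bounded and tends to $0$ in measure, $\langle\mathcal X|U|^4\rangle=o(\varepsilon^2)$, and (iii) follows.

Finally, $|j|\lesssim1/\varepsilon$ on $\mathcal B$, and $|j-w|\le R/\varepsilon+|\rho-1||w|$ outside $\mathcal B$. Each of these contributions tends to $0$ in $L^2$. ∎

We can now remove the renormalization from the collision term.

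**Lemma 2.6 (Conservation defect).** *Let $P(t,x,\xi)$ be a polynomial of degree at most $2$ in $\xi$, with bounded coefficients. Then*
$$
\int_0^T\Big|\mathcal C_{\Gamma_1}(P\chi_K)-\iint\mathcal X\mathcal X_*\,q\;\sigma\cdot\nabla_\xi P\,ff_*\,dz\,dz_*\Big|\,dt=o(\varepsilon^3).
$$

*Proof.* Let $\psi=P\chi_K$, so that $|\psi|\lesssim K^2$ and $|\nabla_\xi\psi|\lesssim1+|\xi|$. We treat the two terms of (2.2) separately.

*The term containing $\Gamma_1'$.* The field $\Xi=\Gamma_1'(G)\nabla_\xi\psi-\mathcal X\mathcal X_*\nabla_\xi P$ is supported in $\Omega$ and satisfies $|\Xi|\lesssim1+|\xi|$. If $\mathcal X\mathcal X_*=1$, it vanishes unless $G\ge2$ or $|\xi|\ge K/2$. If $\mathcal X\mathcal X_*=0$, it vanishes unless $G\le3$. By Lemma 2.5,
$$
\langle|\sigma|^2|\Xi|^2ff_*\rangle\lesssim\langle\mathcal XR\rangle+|\mathcal B|+\langle(1-\mathcal X)\rho\rangle=o(\varepsilon^2).
$$
Since $\langle D\rangle\lesssim\varepsilon^4$, we get $\langle|q\,\sigma\cdot\Xi|ff_*\rangle=o(\varepsilon^3)$.

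*The term containing $\Gamma_1''$.* Choose a smooth nondecreasing function $\Theta$ such that $\Theta'$ is supported in $[\frac32,4]$ and $\Theta'\ge1$ on $[2,3]$. Set $n=\int\psi^2\Theta'(G)f\,d\xi$. Using $\sigma\cdot\zeta=\bar q+\sigma\cdot U_*$ and (2.6), the $L^1(0,T)$ norm of this term is at most a constant times
$$
K^2\varepsilon^4+\varepsilon^2\langle\rho_*(\sigma\cdot U_*)^2n\rangle^{1/2}.
$$
It remains to show that the last bracket is $o(\varepsilon^2)$. The function $n$ is bounded, and tends to $0$ in $L^1$ by (2.4). Hence Lemma 2.5(iv) gives
$$
\langle\mathcal X_*\rho_*(\sigma\cdot U_*)^2n\rangle\lesssim\varepsilon^2\langle|w|^2\,\omega_\varepsilon*n\rangle=o(\varepsilon^2).
$$
On $\mathcal B$, the kinetic energy is only known to be $O(\varepsilon^2)$, so we must gain a power of $U_*$. An integration by parts yields
$$
\int\psi^2\Theta'(G)\,(\sigma\cdot\zeta)\,f\,d\xi=\int\Theta(G)\;\sigma\cdot(\xi\psi^2-\nabla_\xi\psi^2)\,M\,d\xi=O(|\sigma|).
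$$
Consequently,
$$
|\sigma\cdot U_*|\,n\le C|\sigma|+n^{1/2}\Big(\int\psi^2\Theta'(G)\,\bar q^2f\,d\xi\Big)^{1/2}.
$$
We multiply by $|\sigma\cdot U_*|$ and apply Young's inequality:
$$
(\sigma\cdot U_*)^2n\lesssim|\sigma|^2|U_*|+K^4\int\mathbf 1_{G\le4}\,\bar q^2f\,d\xi .
$$
By (2.6) and Lemma 2.5(i),
$$
\langle(1-\mathcal X_*)\rho_*(\sigma\cdot U_*)^2n\rangle\lesssim\langle(1-\mathcal X)\rho|U|\rangle+K^4\varepsilon^4=o(\varepsilon^2).\qquad∎
$$

### 2.3. Asymptotic behaviour of the momentum

**Theorem 2.7 (Incompressible limit of approximate kinetic solutions).** *Let $f$ be an approximate kinetic solution with energy $E_0$, and assume that $\varepsilon^{-1}\rho U|_{t=0}\to u_0$ in $H^{-s}$. Then, up to a subsequence, there is $u\in\mathcal L(u_0,E_0)$ such that*
$$
\mathbb P\,\frac{\rho U}\varepsilon\to u\quad\text{and}\quad\int_0^{\,\cdot}(\mathrm{Id}-\mathbb P)\frac{\rho U}\varepsilon\,dt\to0\qquad\text{in }C([0,T];H^{-s}).
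$$

*Proof.* By (2.5), we may replace $\rho U/\varepsilon$ by $j$, which is bounded in $L^\infty(0,T;L^2)$. We write $h=h_{\Gamma_1}$.

*Step 1: the stresses.* With $y=x-\varepsilon a$, define
$$
e(t,x,a)=\frac{\mathcal X\mathcal X_*}{\varepsilon^2}\,\sigma(a)\cdot(U-U_*),\qquad A(t,x)=\int\mathcal X_*\,\sigma\otimes\sigma\,\rho_*\,dy,
$$
$$
\Sigma(t,x)=\frac{\mathcal X}{\varepsilon^2}\int(\xi-U)\otimes(\zeta-U)f\,d\xi=\frac{\mathcal X}{\varepsilon^2}\Big(\int(\xi-U)\otimes(\xi-U)f\,d\xi-\rho\,\mathrm{Id}\Big).
$$
The matrix $A$ is bounded and tends to $\lambda\,\mathrm{Id}$ in measure. The pairs with $\mathcal X\mathcal X_*=1$ belong to $\Omega$, and expanding $q^2$ on them gives
$$
D\ge\frac{\varepsilon^4}2\iint\rho\rho_*e^2\,dx\,da+\int\mathcal X\,(\zeta-U)\cdot A(\zeta-U)\,f\,dz.\tag{2.9}
$$
So $e$ is bounded in $L^2$. The same holds for $\Sigma$, because $|\Sigma|^2\lesssim\varepsilon^{-4}\mathcal XI$. Along a subsequence, $j$ and $w$ converge weakly in $L^2$ to the same limit $u$, while $e\rightharpoonup\bar e$ and $\Sigma\rightharpoonup\bar\Sigma$.

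The difference $e-\varepsilon^{-1}\sigma(a)\cdot(w(x)-w(x-\varepsilon a))$ is $O(\varepsilon^{-2}|\mathcal B|)=o(1)$ in $L^1$. Hence $\bar e=\sigma(a)\cdot(\mathbb Du)a$. It follows that $\mathbb Du\in L^2$, and $u\in L^2(0,T;H^1)$ by Korn's inequality.

*Step 2: the balance equations.* Outside $\mathcal B$, up to errors $O(R+\varepsilon^{10})$, we have $\varepsilon r=\rho-1$ and
$$
\int h\,\xi\otimes\xi\,\chi_KM\,d\xi=(\rho-1)\,\mathrm{Id}+\rho U\otimes U+\varepsilon^2\Sigma .
$$
On $\mathcal B$, the moments of $h$ are bounded. Lemma 2.5 thus yields
$$
\frac1{\varepsilon^2}\int h\,\xi\otimes\xi\,\chi_KM\,d\xi=\frac r\varepsilon\,\mathrm{Id}+j\otimes j+\Sigma+o(1)\qquad\text{in }L^1 .
$$
Let $\phi(x)$ be a smooth function and $\varphi(x)$ a smooth vector field. We apply (H2) to $\varepsilon^{-1}\phi\chi_K$ and to $\varepsilon^{-1}(\xi\cdot\varphi)\chi_K$, use Lemma 2.6, and symmetrize the collision term in $(x,y)$. This gives
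$$
\frac d{dt}\int r\phi=\frac1\varepsilon\int j\cdot\nabla\phi+o(1),\tag{2.10}
$$
$$
\frac d{dt}\int j\cdot\varphi=\frac1\varepsilon\int r\operatorname{div}\varphi+\int(j\otimes j+\Sigma):\nabla\varphi-\frac12\iint\rho\rho_*\,e\;\sigma(a)\cdot\frac{\varphi(x)-\varphi(x-\varepsilon a)}\varepsilon\,dx\,da+o(1).\tag{2.11}
$$
In these two equations, $o(1)$ is the sum of a term tending to $0$ in $L^1(0,T)$ and of the derivative of a function which is uniformly $O(\varepsilon^8)$. Equation (2.10) shows that $\operatorname{div}u=0$. Since $j$ is bounded in $L^\infty(0,T;L^2)$, the second convergence of the theorem follows.

*Step 3: the kinetic stress.* Outside $\mathcal B$,
$$
\int|h-(\rho-1)-U\cdot\xi|\,M\,d\xi\lesssim R+I^{1/2}+|U|^2+|\rho-1||U| .
$$
By (2.4) and Lemma 2.5, $h/\varepsilon$ therefore converges weakly in $L^2(M\,dt\,dz)$, along a subsequence, to a function of the form $\bar r(t,x)+u\cdot\xi$.

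Let $B(t,x)$ be a smooth symmetric matrix field, compactly supported in $t\in(0,T)$, and let $P=\xi\cdot B\xi$. Then
$$
\frac1{\varepsilon^2}\langle\mathcal X\mathcal X_*\,q\;\sigma\cdot\nabla_\xi P\,ff_*\rangle=2\langle\operatorname{tr}(AB\Sigma)\rangle+2\varepsilon\langle\rho\rho_*\,e\;\sigma(a)\cdot Bw\rangle\longrightarrow2\lambda\langle B:\bar\Sigma\rangle .
$$
Passing to the limit in (H2) with $\psi=P\chi_K$, and using $\operatorname{div}u=0$, we find
$$
2\lambda\langle B:\bar\Sigma\rangle=\langle(\bar r+u\cdot\xi)(\xi\cdot\nabla_xP)M\rangle=-2\langle B:\mathbb Du\rangle .
$$
Hence $\bar\Sigma=-2\nu_K\mathbb Du$.

*Step 4: the convection term.* We filter the acoustic waves as in [24, 18]. For $k\in2\pi\mathbb Z^d$, let $r_k$ and $j_k$ be the Fourier coefficients of $r$ and $j$. For $k\ne0$, set
$$
b_k^\pm=e^{\pm i|k|t/\varepsilon}\Big(r_k\pm\frac k{|k|}\cdot j_k\Big).
$$
The terms of order $1/\varepsilon$ in (2.10)–(2.11) cancel in the equations for $b_k^\pm$ and $(\mathbb Pj)_k$. The remaining terms are equi-integrable in time, apart from the derivatives of uniformly small functions. By Ascoli's theorem, all these coefficients converge uniformly along a subsequence. Thus $\mathbb Pj\to u$ in $C([0,T];H^{-s})$, $u$ is weakly continuous in $L^2$, and $u(0)=\mathbb Pu_0$.

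Let $\operatorname{div}\varphi=0$. By Lemma 2.4, finitely many modes of $j$ suffice to compute the limit of $\int_0^t\int j\otimes j:\nabla\varphi$. Up to a uniformly small error, the gradient part of $j_k$ is a combination of $e^{\pm i|k|t/\varepsilon}$ with fixed continuous amplitudes. Its products with solenoidal modes, and with gradient modes $l$ such that $|l|\ne|k|$, therefore tend weakly to $0$. If $|l|=|k|$, then
$$
\operatorname{div}\big((k\otimes l+l\otimes k)e^{i(k+l)\cdot x}\big)=(|k|^2+k\cdot l)\,\nabla e^{i(k+l)\cdot x},
$$
which is orthogonal to $\varphi$. The limit is thus $\int_0^t\int u\otimes u:\nabla\varphi$.

For symmetric trace-free matrices $B$ and $B'$, the fourth moments of the uniform measure on the sphere give
$$
\frac12\int(\sigma(a)\cdot Ba)(\sigma(a)\cdot B'a)\,da=2\nu_D\,B:B' .\tag{2.12}
$$
The two viscous terms of (2.11) therefore converge weakly to $-2(\nu_K+\nu_D)\int\mathbb Du:\mathbb D\varphi$, which equals $-\nu\int\nabla u:\nabla\varphi$. So $u$ solves (1.3).

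*Step 5: the energy inequality.* For a smooth divergence-free field $\varphi$,
$$
\frac{H(t)}{\varepsilon^2}\ge\frac1{2\varepsilon^2}\int\rho|U|^2\ge\int\frac{\rho U}\varepsilon\cdot\varphi-\frac12\int\rho|\varphi|^2 .
$$
Hence $\liminf\varepsilon^{-2}H(t)\ge\frac12\|u(t)\|_{L^2}^2$ for every $t$.

We now divide (2.9) by $\varepsilon^4$ and integrate over $(0,t)$. By weak lower semicontinuity and (2.12), the lower limit of the first term is at least $\nu_D\int_0^t\|\nabla u\|_{L^2}^2$. For the second one, let $B$ be a smooth symmetric matrix field. Since $A\ge0$,
$$
(\zeta-U)\cdot A(\zeta-U)\ge2\varepsilon^2(\zeta-U)\cdot AB(\xi-U)-\varepsilon^4B(\xi-U)\cdot AB(\xi-U).
$$
The lower limit of this term is thus at least $\lambda\int_0^t\int(2B:\bar\Sigma-|B|^2)$. Letting $B\to\bar\Sigma$ in $L^2$ gives $\nu_K\int_0^t\|\nabla u\|_{L^2}^2$. Inequality (2.1) now follows from (H1). ∎

## 3. Smoothing and unknowns

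We return to the particle system, with $N=N(\varepsilon)\ge\varepsilon^{-n_0}$. We write $z_i=(x_i,v_i)$ and $Z=(z_1,\dots,z_N)$, and we set
$$
\kappa=N^{-\alpha},\qquad\delta=\kappa^{3/5},\qquad\ell=\log N,\qquad\Lambda=\ell/\varepsilon .
$$
The exponents $\alpha$ and $n_0$ are chosen below. The spatial scale $\delta$ must be smaller than $\kappa^{1/2}$ for the friction term to be consistent. It must also remain close to $\kappa^{1/2}$ for the transport term to be consistent near vacuum.

**Definition 3.1 (Smoothed empirical density).** Let $\eta(x,\xi)$ be the product of the periodized Gaussian of variance $\delta^2$ in $x$ and the Gaussian of variance $\kappa$ in $\xi$. We set
$$
\eta_i(z)=\eta(z-z_i),\qquad f=\frac1N\sum_i\eta_i,
$$
and we use for $f$ the notation of Section 2.

**Definition 3.2 (Negligible terms and tails).** From now on, $C$ and $c$, when used as exponents, are positive numbers depending only on $d$. A quantity is *negligible* if it is $O(\Lambda^C\kappa^c)$. A *tail* is a function whose $L^1$ and $L^\infty$ norms are $O(N^{-m})$ for every $m$.

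Only finitely many negligible quantities occur below, and their exponents do not depend on $\alpha$ or $n_0$. We first fix $\alpha=\alpha(d)$ so small that all the terms of the form $\kappa^{-C}N^{-1/4}$ that we meet are at most $\kappa$. Let $\Lambda^{C}\kappa^{c}$ be a common bound for the negligible quantities, and set $\tau=\kappa^{c/2}$. We then fix $n_0=n_0(d)\ge8$ so large that
$$
\Lambda^C\kappa^c=o(\tau),\qquad\tau\le\varepsilon^{10}.\tag{3.1}
$$

Outside the set $\{|x|\le\ell\delta,\ |\xi|\le\ell\kappa^{1/2}\}$, the kernel $\eta$ and its derivatives are tails, even with polynomial weights. In particular,
$$
|\nabla_xf|\lesssim\ell\delta^{-1}f+\text{tail},\qquad|\nabla_\xi f|\lesssim\ell\kappa^{-1/2}f+\text{tail}.\tag{3.2}
$$
We also have the exact relation
$$
v_i\eta_i=\xi\eta_i+\kappa\nabla_\xi\eta_i .\tag{3.3}
$$

The kernel $\sigma$ is discontinuous at the origin, but it satisfies $|\sigma(a)-\sigma(a')|\lesssim|a-a'|+\min(1,|a-a'|/|a|)$. We can thus fix a function $\beta(x)=\Lambda^C\min(1,\delta/|x|)$ such that, for small $\varepsilon$,
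$$
|\sigma_{ij}-\sigma_\varepsilon(x-y)|\le\beta(x-y)\quad\text{if }|x-x_i|,\,|y-x_j|\le\ell\delta,\qquad\|\beta\|_{L^2}\lesssim\Lambda^{C}\delta .\tag{3.4}
$$
The last bound uses $d\ge2$.

**Definition 3.3 (Pair fluxes).** Let $\theta^0_{ij}=1$. For $1\le m\le d$, let $\theta^m_{ij}(x,y)$ be the $m$-th component of $(\sigma_{ij}-\sigma_\varepsilon(x-y))/\beta(x-y)$, truncated to $[-1,1]$. We set
$$
Y_{ij}(z,z_*)=\eta_j(z_*)\,(\nabla_\xi\eta_i+v_i\eta_i)(z)-\eta_i(z)\,(\nabla_\xi\eta_j+v_j\eta_j)(z_*),
$$
and, for $0\le m\le d$,
$$
Q_m=\frac1{N^2}\sum_{i,j}\theta^m_{ij}\,\sigma_{ij}\cdot Y_{ij},\qquad D_m=\frac12\iint\frac{Q_m^2}{ff_*}\,dz\,dz_* .
$$

The flux $Q_0$ is the particle counterpart of $qff_*$. Indeed, (3.3) gives
$$
Q_0-qff_*=\kappa\,\sigma\cdot(f_*\nabla_\xi f-f\nabla_{\xi_*}f_*)+\frac1{N^2}\sum_{i,j}(\sigma_{ij}-\sigma)\cdot Y_{ij}.\tag{3.5}
$$
The fluxes $Q_1,\dots,Q_d$ will control the error made in the direction of the friction force.

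## 4. Asymptotic analysis of the zero Mach limit for the particle system

### 4.1. Initial data

Let $r_0\in L^2(\mathbb T^d)$ have zero mean and let $u_0\in L^2(\mathbb T^d)^d$. Choose $(r_0^\varepsilon,u_0^\varepsilon)\to(r_0,u_0)$ in $L^2$, with $\int r_0^\varepsilon=0$ and $|r_0^\varepsilon|+|u_0^\varepsilon|\le\varepsilon^{-1/2}$.

**Assumption on the initial data.** The $z_i(0)$ are independent of each other and of the Brownian motions, with common density
$$
(1+\varepsilon r_0^\varepsilon(x))\,M(v-\varepsilon u_0^\varepsilon(x)).\tag{4.1}
$$
We set $E_0=\frac12\|r_0\|_{L^2}^2+\frac12\|u_0\|_{L^2}^2$. The data may be ill-prepared, since neither $r_0$ nor $\operatorname{div}u_0$ has to vanish.

We say that an event holds *with high probability* if its probability tends to $1$ as $\varepsilon\to0$. Let $F_0$ be the density of $Z(0)$ with respect to the equilibrium measure $\mathcal G=(M\,dx\,dv)^{\otimes N}$. Then $\log F_0(Z(0))$ is a sum of $N$ independent variables with mean $\varepsilon^2(E_0+o(1))$ and variance $O(\varepsilon^2)$. Similarly, $u_\varepsilon(0)$ has mean $(1+\varepsilon r_0^\varepsilon)u_0^\varepsilon$ and variance $O(1/(N\varepsilon^2))$ in $H^{-s}$. Hence, with high probability,
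$$
\frac1N\log F_0(Z(0))\le\varepsilon^2(E_0+o(1)),\qquad\|u_\varepsilon(0)-u_0\|_{H^{-s}}\le o(1).\tag{4.2}
$$
Here and below, the terms $o(1)$ are deterministic.

### 4.2. A priori estimates

We start with a rough bound on the trajectories.

**Lemma 4.1 (Control of the velocities).** *There is $V=\Lambda^C$ such that the following event $\mathcal A$ holds with high probability: for all $i$ and all $t,t'\in[0,T]$ with $|t-t'|\le N^{-3}$,*
$$
|v_i(t)|\le V,\qquad|z_i(t)-z_i(t')|\le N^{-1}.
$$

*Proof.* By Itô's formula, the drift of $N^{-1}\sum|v_i|^2$ is bounded from above by $O(\varepsilon^{-d-2})$. The maximal inequality for nonnegative supermartingales shows that, with high probability, this quantity stays below $\varepsilon^{-d-3}$.

Write (1.1) as $dv_i=(-A_iv_i+b_i)\,dt+dm_i$, where $A_i$ is a nonnegative matrix and $m_i$ a martingale. On the above event, $|A_i|+|b_i|\lesssim\varepsilon^{-C}$. The quadratic variation of $m_i$ grows at a rate $O(\varepsilon^{-d-2})$. The exponential martingale inequality and a union bound then give, with high probability,
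$$
|v_i(0)|+|m_i(t)|\le\Lambda^C,\qquad|m_i(t)-m_i(t')|\le\Lambda^CN^{-3/2}
$$
for all $i$ and $|t-t'|\le N^{-3}$. Since $A_i\ge0$, we have $\frac d{dt}|v_i-m_i|\le|A_im_i|+|b_i|$. Both assertions follow. ∎

The main estimate is an entropy inequality along individual trajectories.

**Lemma 4.2 (Pathwise entropy inequality).** *With high probability, for $0\le m\le d$ and all $t\in[0,T]$,*
$$
H(t)+\frac1{\varepsilon^2}\int_0^tD_m\le\varepsilon^2(E_0+o(1)).
$$

*Proof.* We apply Proposition A.1, choosing its two test functions so as to recover $D_m$ and $H$. Let $X_{ij}=\sigma_{ij}\cdot(\nabla_{v_i}-\nabla_{v_j})$, and let $X_{ij}^*=-X_{ij}+\sigma_{ij}\cdot v_{ij}$ be its adjoint in $L^2(\mathcal G)$.

*The dissipation.* Let $\mathcal O=\{|\xi|,|\xi_*|\le2V\}$, and define the following functions of $Z$:
$$
\Phi=\frac{\mathbf 1_{\mathcal O}\,Q_m}{ff_*+N^{-1/4}},\qquad\Psi_{ij}=\iint\theta_{ij}^m\,\Phi\;\eta_i(z)\eta_j(z_*)\,dz\,dz_*,\qquad W=\frac1{N^2}\sum_{i\ne j}\Big(X_{ij}^*\Psi_{ij}-\frac12\Psi_{ij}^2\Big).
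$$
The functions $\Psi_{ij}$ have Gaussian decay in $(v_i,v_j)$ and satisfy the assumptions of Proposition A.1.

On $\mathcal O$, the functions $f$ and $Q_m$ are $O(\Lambda^C\kappa^{-C})$. Their derivatives with respect to any single velocity are $O(\Lambda^C\kappa^{-C}/N)$. Thus $|X_{ij}\Phi|\lesssim\Lambda^C\kappa^{-C}N^{-1/2}$, which is negligible. The other terms of $X_{ij}^*\Psi_{ij}$ add up to $\iint\theta^m_{ij}\Phi\,\sigma_{ij}\cdot Y_{ij}$. Moreover, $N^{-2}\sum\Psi_{ij}^2\le\iint\Phi^2ff_*$ by Jensen's inequality. Up to a negligible error, therefore,
$$
W\ge\iint\Big(\Phi Q_m-\frac12\Phi^2ff_*\Big)\ge\frac12\iint_{\mathcal O}\frac{Q_m^2}{ff_*+N^{-1/4}} .
$$
On $\mathcal A$, we have $|Q_m|\lesssim\Lambda^C\kappa^{-1}(1+|\xi|+|\xi_*|)ff_*$. Removing $N^{-1/4}$ from the denominator thus costs $O(\Lambda^C\kappa^{-2}N^{-1/4})$, and the complement of $\mathcal O$ contributes only a tail. Hence, on $\mathcal A$,
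$$
W\ge D_m-\text{negligible},\qquad D_m\lesssim\Lambda^C\kappa^{-2}.\tag{4.3}
$$

*The entropy.* Let $g_t=\log(\kappa+G(t)\mathbf 1_{|\xi|\le2V})$. On $\mathcal A$, this function is bounded by $\Lambda^C$, is constant for $|\xi|>2V$, and has Lipschitz constant $O(\Lambda^C\kappa^{-C})$ on $\{|\xi|\le2V\}$. By the usual covering bound for Lipschitz functions, there is a deterministic finite set $\mathcal N$ of bounded functions, with $\log|\mathcal N|\lesssim\Lambda^C\kappa^{-C}$, which approximates every such $g_t$ within $\kappa$ in the uniform norm. We set
$$
F(Z)=\frac1{|\mathcal N|}\sum_{g\in\mathcal N}\ \prod_{i=1}^N\frac{e^{\eta*g(z_i)}}{\int e^{\eta*g}M\,dz},
$$
so that $\int F\,d\mathcal G=1$.

Since $\eta*M\le e^{\kappa|\xi|^2/2}M$, Jensen's inequality gives
$$
\int e^{\eta*g_t}M\le\int e^{g_t}\,\eta*M\le\kappa+e^{2\kappa V^2},
$$
and the logarithm of the right-hand side is negligible. Furthermore, on $\mathcal A$,
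$$
\frac1N\sum_i\eta*g_t(z_i(t))=\int f(t)\,g_t\ge H(t)-\text{negligible},
$$
because $f\mathbf 1_{|\xi|>2V}$ is a tail and $\log G\lesssim\ell+|\xi|^2$. Finally, $\eta*g_t$ has Lipschitz constant $O(\Lambda^C/\delta)$. We conclude that, on $\mathcal A$,
$$
\frac1N\log F(Z(t'))\ge H(t)-\text{negligible}\qquad\text{if }|t-t'|\le N^{-3}.\tag{4.4}
$$

*Conclusion.* We use (A.1) with $p=1+\varepsilon$ and $a=N\varepsilon^3$, at all times $t'\in[0,T]\cap N^{-3}\mathbb N$. Outside an event of probability at most $(TN^3+1)e^{-N\varepsilon^4/2}$, we get, for all these times,
$$
\frac1N\log F(Z(t'))+\frac1{(1+\varepsilon)\varepsilon^2}\int_0^{t'}W\le\frac1N\log F_0(Z(0))+\varepsilon^3 .
$$
Given $t$, we choose such a $t'$ with $t'\le t<t'+N^{-3}$. The result follows from (4.2), (4.3), (4.4) and (3.1). ∎

**Lemma 4.3 (Consistency of the dissipation).** *On $\mathcal A$, the quantity $\iint_\Omega(Q_0-qff_*)^2/(ff_*)$ is negligible, uniformly in time. Consequently, (H1) holds with high probability.*

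*Proof.* Since $\int|\nabla_\xi f|^2/f\le d/\kappa$, the first term on the right of (3.5) contributes $O(\varepsilon^{-d}\kappa)$. For the second one, the Cauchy–Schwarz inequality and (3.4) give
$$
\frac1{ff_*}\Big|\frac1{N^2}\sum_{i,j}(\sigma_{ij}-\sigma)\cdot Y_{ij}\Big|^2\le\frac1{N^2}\sum_{i,j}\frac{|\sigma_{ij}-\sigma|^2\,|Y_{ij}|^2}{\eta_i(z)\eta_j(z_*)}\lesssim\frac{\Lambda^C}\kappa\,\beta(x-y)^2ff_*+\text{tail}.
$$
For every $x$, we have $\int\mathbf 1_Sf\,d\xi\le4$. Hence
$$
\iint_\Omega\beta(x-y)^2ff_*\le8\|\beta\|_{L^2}^2\lesssim\Lambda^C\delta^2 .\tag{4.5}
$$
As $\delta^2/\kappa=\kappa^{1/5}$, the first assertion is proved. It implies $D^{1/2}\le D_0^{1/2}+\text{negligible}$, and (H1) follows from Lemma 4.2. ∎

**Lemma 4.4 (Approximate renormalization identity).** *With high probability, (H2) holds.*

*Proof.* We work on the intersection of $\mathcal A$ with the event of Lemma 4.2. There, (H1) holds, and hence so does (2.6). Let $\|\psi\|_{W^{1,\infty}}\le1$. All the bounds below are uniform in $\psi$, which may therefore depend on the trajectory. Note that $1/M\lesssim\varepsilon^{-80}$ on the support of $\psi$.

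By Itô's formula and (3.3),
$$
df=-\frac1\varepsilon\operatorname{div}_x(\xi f+\kappa\nabla_\xi f)\,dt+\frac1{\varepsilon^2}\operatorname{div}_\xi J\,dt+d\mathcal M,\qquad J=\frac1{N^2}\sum_{i,j}\int\sigma_{ij}(\sigma_{ij}\cdot Y_{ij})\,dz_* .
$$
For each $z$, $\mathcal M(z)$ is a martingale whose quadratic variation grows at a rate $O(\Lambda^C\kappa^{-C}/N)$. We apply Itô's formula to $\Gamma(G)M$, multiply by $\psi$ and integrate by parts. The left-hand side of (H2) is then bounded by the sum of three errors.

*The noise.* The Itô correction is $O(\Lambda^C\kappa^{-C}/N)$. By the inequalities of Doob and Markov,
$$
\int_{|\xi|\le K}\sup_{t\le T}\Big|\int_0^t\Gamma'(G)\,d\mathcal M\Big|\,dz
$$
is negligible with high probability. This controls the martingale term, after an integration by parts in time.

*The friction.* Let $\Xi=\nabla_\xi(\Gamma'(G)\psi)$. This field is supported in $\{G\le3,\ |\xi|\le K\}$. By (3.2) and (2.6),
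$$
|\Xi|\lesssim\Lambda^C\kappa^{-1/2},\qquad\langle(\sigma\cdot\Xi)^2ff_*\rangle\lesssim1 .
$$
By (3.4) and Definition 3.3, we have, up to the integral of a tail,
$$
\int J\cdot\Xi\,dz-\mathcal C_\Gamma(\psi)=\iint(\sigma\cdot\Xi)(Q_0-qff_*)+\sum_{m=1}^d\iint\beta(x-y)\,\Xi_m\,Q_m .
$$
The first term is negligible in $L^1(0,T)$ by the Cauchy–Schwarz inequality and Lemma 4.3. By (4.5) and Lemma 4.2, each of the others is $O(\Lambda^C\kappa^{-1/2}\delta\langle D_m\rangle^{1/2})=O(\Lambda^C\kappa^{1/10})$.

*The transport.* The remaining error is $\varepsilon^{-1}\kappa\langle|\nabla_\xi f\cdot\nabla_x(\Gamma'(G)\psi)|\rangle$. By (3.2), it is at most a constant times
$$
\Lambda^C\kappa^{1/2}+\Lambda^C\frac\kappa\delta\,\mathcal E,\qquad\mathcal E=\langle\mathbf 1_{G\le4,\,|\xi|\le K}\,|\nabla_\xi f|\rangle .\tag{4.6}
$$
The obvious bound $\mathcal E\lesssim\kappa^{-1/2}$ is not sufficient. We improve it by showing that the friction can degenerate only where the truncated density $\rho^\flat=\int\mathbf 1_{G\le4}f\,d\xi$ is small.

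Divide $\mathbb T^d$ into cubes of side comparable to $\varepsilon$, so small that $|\sigma|^2\gtrsim\varepsilon^{-d}$ when $x\ne y$ lie in the same cube. This is possible because $\varpi(0)>0$. Let $\bar\rho$ be the mean value of $\rho^\flat$ on such a cube, let $x$ belong to this cube, and let $\mathbf n$ be a unit vector. Since $\rho^\flat\le4$, there is a constant $c_1>0$ such that the slab $\{y:\ |\mathbf n\cdot(x-y)|\le c_1\bar\rho\,\varepsilon\}$ contains at most half of the truncated mass of the cube. On the rest of the cube, $(\sigma\cdot\mathbf n)^2\gtrsim\varepsilon^{-d}\bar\rho^2$. Therefore
$$
\int(\sigma\cdot\mathbf n)^2\rho_*\,dy\gtrsim\bar\rho^3 .
$$
On the set where $\bar\rho\ge\kappa^{1/6}$, estimate (2.6) thus bounds the integral of $\mathbf 1_{G\le4}|\zeta|^2f$ by $O(\kappa^{-1/2})$. Since $|\nabla_\xi f|\le(|\zeta|+|\xi|)f$, this set contributes $O(\kappa^{-1/4}+K)$ to $\mathcal E$.

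At each time, the other cubes carry a truncated mass of at most $\kappa^{1/6}$. By (3.2), they contribute $O(\ell\kappa^{-1/3})$. Altogether $\mathcal E\lesssim\Lambda\kappa^{-1/3}$, and (4.6) is $O(\Lambda^C\kappa^{1/15})$.

The three errors are negligible, and (3.1) concludes the proof. ∎

### 4.3. Incompressible limit of the particle system

The main result is obtained by combining these estimates with Theorem 2.7.

**Theorem 4.5 (Incompressible limit of dissipative particle dynamics).** *For every $d\ge2$, there is $n_0=n_0(d)$ with the following property. Let $T>0$, $s>d/2+1$ and $N=N(\varepsilon)\ge\varepsilon^{-n_0}$. Let $Z$ solve (1.1) with the initial data (4.1), and let $\nu$ be given by (1.4). Then, as $\varepsilon\to0$,*
$$
\inf_{u\in\mathcal L(u_0,E_0)}\ \sup_{t\le T}\|\mathbb Pu_\varepsilon(t)-u(t)\|_{H^{-s}}+\sup_{t\le T}\Big\|\int_0^t(\mathrm{Id}-\mathbb P)u_\varepsilon\Big\|_{H^{-s}}\longrightarrow0
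$$
*in probability.*

*Proof.* The density $f$ has the regularity required in Definition 2.2. It satisfies (H3), because $|\nabla_xf|\le\kappa^{-C}$ and $\tau$ is a fixed power of $\kappa$. By Lemmas 4.1–4.4, there are events $\mathcal A_\varepsilon\subset\mathcal A$, of probability tending to $1$, on which (H1), (H2) and (4.2) hold.

The field $\rho U/\varepsilon$ is the convolution of $u_\varepsilon$ with the Gaussian of variance $\delta^2$. Since $H^s\subset W^{1,\infty}$, we have on $\mathcal A_\varepsilon$
$$
\sup_{t\le T}\|u_\varepsilon-\rho U/\varepsilon\|_{H^{-s}}\lesssim\delta V/\varepsilon,
$$
which is negligible.

Suppose that the conclusion fails. Then, along a sequence $\varepsilon\to0$, the quantity in the statement exceeds a fixed positive number with a probability bounded from below. For each small $\varepsilon$ of this sequence, pick a trajectory in $\mathcal A_\varepsilon$ for which this happens. The corresponding densities form an approximate kinetic solution with energy $E_0$ and initial momentum $u_0$. Theorem 2.7 yields a contradiction. ∎

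**Remark 4.6 (Identification of the limit).** If $d=2$, the set $\mathcal L(u_0,E_0)$ has a single element, and $\mathbb Pu_\varepsilon$ converges to it in probability. If $r_0=0$ and $\operatorname{div}u_0=0$, then (2.1) is Leray's usual energy inequality. In that case, weak–strong uniqueness gives convergence to the smooth solution, as long as one exists. For ill-prepared data, $E_0$ also contains the initial acoustic energy. We refer to [6] for these classical uniqueness results.

**Remark 4.7 (Limits of the result).** The exponent $n_0$ has not been optimized. At fixed density $N\varepsilon^d$, formula (1.4) is not expected to be exact [20], and our proof says nothing about that regime. Conservative forces are not covered either, because Lemma 2.4 relies on free transport.

## Appendix A. Existence of the dynamics and a Feynman–Kac estimate

In this appendix, $\varepsilon$ and $N$ are fixed. The generator of (1.1) is
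$$
\frac1\varepsilon\sum_iv_i\cdot\nabla_{x_i}+\frac1{\varepsilon^2}L_0,\qquad L_0=-\frac1{2N}\sum_{i\ne j}X_{ij}^*X_{ij}.
$$

**Proposition A.1.** *Let $Z(0)$ have a positive density $F_0$ with respect to $\mathcal G$. Then (1.1) has a unique global solution, whose positions remain almost surely distinct.*

*Let $\Psi_{ij}(Z)$ be smooth in the velocities, and set $W=N^{-2}\sum_{i\ne j}(X_{ij}^*\Psi_{ij}-\frac12\Psi_{ij}^2)$. Assume that $\Psi_{ij}$, $W$ and their velocity derivatives are bounded, and continuous where the positions are distinct. Let $F>0$ be bounded and continuous, with $\int F\,d\mathcal G=1$. Then, for $t\ge0$, $a>0$, $p>1$ and $p'=p/(p-1)$,*
$$
\operatorname{Prob}\Big(\log F(Z(t))+\frac N{p\,\varepsilon^2}\int_0^tW(Z)\ge\log F_0(Z(0))+a\Big)\le e^{-a/p'}.\tag{A.1}
$$

*Proof.* We use a time splitting, in the spirit of [25]. It alternates a step with frozen positions, generated by $\varepsilon^{-2}L_0$, and a step of free transport. The first step is an Ornstein–Uhlenbeck process, and both steps preserve $\mathcal G$. By the usual localized Gronwall argument, the splitting converges in probability, locally uniformly in time, as long as the solution of (1.1) stays in a region where the coefficients are locally Lipschitz.

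*Existence.* Modify $\sigma_\varepsilon$ in a ball of radius $\varrho$ around the origin so as to make it Lipschitz. The modified system has coefficients of linear growth, hence a unique global solution, and the splitting shows that it preserves $\mathcal G$.

Let $\phi$ be a cut-off function equal to $1$ on this ball and supported in the double ball, with $|\nabla\phi|\lesssim1/\varrho$. Starting from $\mathcal G$, the probability that $|x_i-x_j|\le\varrho$ at some time before $T$ is at most
$$
\int\phi(x_i-x_j)\,d\mathcal G+\frac T\varepsilon\int|\nabla\phi(x_i-x_j)|\,|v_{ij}|\,d\mathcal G=O(\varrho^{d-1}).
$$
Letting $\varrho\to0$ proves the first assertion for $\mathcal G$-almost every initial configuration.

*The estimate.* For fixed positions and a smooth positive function $g$ of the velocities, let
$$
\mathcal I(g)=\frac1{2N}\sum_{i\ne j}\int\frac{(X_{ij}g)^2}g\,M^{\otimes N}dv .
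$$
Integration by parts and Young's inequality give
$$
\int NWg\,M^{\otimes N}dv=\frac1N\sum_{i\ne j}\int\Big(\Psi_{ij}X_{ij}g-\frac12\Psi_{ij}^2\,g\Big)M^{\otimes N}dv\le\mathcal I(g).
$$
Set $\widetilde W=NW/(pp'\varepsilon^2)$. Let $g$ solve $\partial_tg=\varepsilon^{-2}L_0g+\widetilde Wg$, with a smooth initial datum which is bounded together with its derivatives and bounded away from $0$. Since $(p'-1)/p'^2=1/(pp')$,
$$
\frac1{p'}\frac d{dt}\int g^{p'}M^{\otimes N}dv=\frac1{pp'\varepsilon^2}\Big(-\mathcal I(g^{p'})+\int NWg^{p'}M^{\otimes N}dv\Big)\le0 .
$$
By positivity and density, the Feynman–Kac semigroup of the frozen step is a contraction of $L^{p'}(\mathcal G)$. Free transport is an isometry of this space. Hölder's inequality therefore gives, for the split process started from $\mathcal G$,
$$
\mathbb E_{\mathcal G}\Big[F_0(Z(0))^{1/p}\exp\Big(\int_0^t\widetilde W(Z)\Big)F(Z(t))^{1/p'}\Big]\le1 .
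$$
By dominated convergence, the same inequality holds for the solution of (1.1). For the initial law $F_0\,\mathcal G$, it reads
$$
\mathbb E\exp\Big(\frac1{p'}\Big[\log F(Z(t))+\frac N{p\,\varepsilon^2}\int_0^tW(Z)-\log F_0(Z(0))\Big]\Big)\le1,
$$
and Markov's inequality yields (A.1). ∎
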